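\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[centering]{geometry}

\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}[theor]{Lemma}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{defi}[theor]{Definition}
\theoremstyle{remark}
\newtheorem{rems}[theor]{Remarks}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}\newcommand{\QQ}{\mathbb Q}\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}\newcommand{\PP}{\mathbb P}
\newcommand{\cX}{\mathcal X}\newcommand{\cU}{\mathcal U}\newcommand{\cH}{\mathcal H}
\newcommand{\cY}{\mathcal Y}\newcommand{\cT}{\mathcal T}
\newcommand{\lo}{\longrightarrow}\newcommand{\ol}{\overline}
\DeclareMathOperator{\Griff}{Griff}\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Res}{Res}
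\DeclareMathOperator{\AJ}{AJ}\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\hw}{hw}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\prim}{\mathrm{prim}}

\begin{document}

\title[Griffiths groups of Fano manifolds of Calabi--Yau type]{The Griffiths group
of every Fano complete intersection of Calabi--Yau type has infinite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction.}

\subsection{Griffiths groups and Fano manifolds of Calabi--Yau type.}
Let $V$ be a smooth projective variety of odd dimension $2n+1$ over an algebraically
closed field of characteristic zero. We write $\Griff(V)$ for the $\QQ$-vector space of
homologically trivial cycles of codimension $n+1$ with rational coefficients, modulo
algebraic equivalence. It does not change under extensions of algebraically closed
fields. Griffiths \cite{Gr} discovered that it can be non-zero, and Clemens \cite{Cl}
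that it can be infinite-dimensional. Their example, the very general quintic threefold,
was generalised by Voisin \cite{Vo1}, \cite{Vo2} to very general members of non-trivial
complete families of Calabi--Yau threefolds.

Certain Fano manifolds of higher dimension have a middle cohomology of the same shape as
a Calabi--Yau threefold: its non-zero Hodge numbers are $1,h,h,1$. Following Iliev and
Manivel \cite{IM} they are said to be \emph{of Calabi--Yau type}. Among smooth complete
intersections in weighted projective spaces there are three such families
(cf.\ \cite{IM}, \cite{FIK}):
\begin{itemize}
\item[(I)] cubic sevenfolds in $\PP^8$;
\item[(II)] double covers of $\PP^5$ branched along a quartic;
\item[(III)] complete intersections of a quadric and a cubic in $\PP^7$.
\end{itemize}

\subsection{The main result.}
The Griffiths group is known to have infinite rank for a very general member of each
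family. We show that there are no exceptional members.

\begin{theor}\label{main}
Let $V$ be any smooth complex variety of type {\rm(I)}, {\rm(II)} or {\rm(III)}. Then
$\Griff(V)$ is an infinite-dimensional $\QQ$-vector space.
\end{theor}

\begin{rems}
\begin{itemize}
\item[(a)] For very general $V$, Theorem~\ref{main} is due to Albano and Collino
\cite{AC} in case (I), and to Favero, Iliev and Katzarkov \cite{FIK} in cases (II) and
(III). These proofs follow Voisin's method: they deform $V$ and compute infinitesimal
invariants of normal functions. They therefore leave out an unspecified countable union
of subvarieties of the moduli space, and say nothing about a prescribed $V$ defined over
$\ol\QQ$. In our proof $V$ does not move.
\item[(b)] As in \cite{Vo1} and \cite{AC}, our cycles come from isolated Hodge classes on
divisors. They are produced $p$-adically, in analogy with the quasi-canonical liftings of
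Gross \cite{Gro}. The idea of proving infinite generation through a Galois action on
cycles goes back to Schoen \cite{Sc} and Nori \cite{No}.
\item[(c)] We detect cycles with $p$-adic Abel--Jacobi maps, and make no claim about the
image of the complex Abel--Jacobi map.
\end{itemize}
\end{rems}

\subsection{An arithmetic refinement.}
Theorem~\ref{main} will be deduced from a statement on fields of definition.

\begin{theor}\label{arith}
Let $V$ be as in Theorem~\ref{main}, defined over a finitely generated field
$F\subset\CC$. For infinitely many primes $p$ there exist an embedding
$F\hookrightarrow\QQ_p$, a finite unramified extension $K$ of $\QQ_p$, and a
homologically trivial cycle on $V$ defined over $K'=K(p^{1/(p-1)})$, whose class in
$\Griff(V_{\ol\QQ_p})$ is not fixed by $\Gal(K'/K)$.
\end{theor}

\begin{cor}
If $F$ is a number field, the representation of $\Gal(\ol F/F)$ on $\Griff(V_{\ol F})$
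is ramified at infinitely many primes.
\end{cor}

\subsection{Strategy of the proof.}
(i) Put $X=V$ in cases (I) and (II). In case (III) let $X$ be the blow-up of $\PP^7$
along $V$, so that $\Griff(X)=\Griff(V)$. Write $\dim X=2k+1$. In
section~\ref{geometry} we study a family $(Y_b)_{b\in B}$ of smooth divisors of $X$. It
gives an exact sequence of variations of mixed Hodge structure on $B$
\begin{equation}\label{seq}
0\lo\cX\lo\cU\lo\cH\lo0,
\end{equation}
with fibres $H^{2k+1}(X,\QQ(k+1))$, $H^{2k+1}(X\setminus Y_b,\QQ(k+1))$ and
$H^{2k}_\prim(Y_b,\QQ(k))$. Two maps of vector bundles play the main role:
\[
\kappa:\cU\lo\cH/F^0\cH,\qquad
\omega:\cU\lo\cU/F^{-1}\cU=\cX/F^{-1}\cX\simeq\mathcal O_B .
\]
The first is the obstruction for a class on $Y_b$ to be a Hodge class. Where it vanishes,
the second computes a component of the Abel--Jacobi invariant which is zero on
algebraically trivial cycles.

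(ii) The target of $\kappa$ has rank $\dim B$. So for a flat section $\ell$ of $\cU$ the
equation $\kappa(\ell)=0$ typically has isolated solutions, and the value of
$\omega(\ell)$ at such a solution is a locally defined function of $\ell$. In
section~\ref{trans} we prove a statement of Ax--Lindemann type, which prevents this
function from being quadratic along a line.

\begin{theor}\label{AL}
Let $b\in B$ be Hodge generic for $\cU$. Let $\ell_0,\ell_1,\ell_2$ be flat sections of
$\cU_\CC$ near $b$, with $\ell_0\notin\cX_\CC$. Let $\gamma:(\CC,0)\to(B,b)$ be a
holomorphic arc such that, for all small $\tau$, both $\kappa$ and $\omega$ vanish on
$\ell_0+\tau\ell_1+\tau^2\ell_2$ at the point $\gamma(\tau)$. Then $\gamma$ is constant.
\end{theor}

In section~\ref{general} we deduce that there is one Hodge class $\lambda$, on one
divisor $Y_{b_0}$, for which a version of this statement holds at a finite order. That
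version survives reduction modulo almost all primes.

(iii) In section~\ref{lift} we show that, for suitable $p$, the class $\lambda$ returns to
the Hodge filtration at a second point $b$ of the $p$-adic residue disc of $b_0$. This
point is defined over $K(\pi)$, where $\pi^{p-1}=p$. The key observation is that, modulo
$p$, the $p$-adic parallel transport of a lift $\ell_0$ of $\lambda$ from $b_0$ to $b$
looks like the formal parallel transport of a vector $\ell_0+\pi\ell_1+\pi^2\ell_2$
along an arc with parameter $\pi$. By (ii), the value of $\omega$ on it cannot lie in $K$.

(iv) In section~\ref{final} we identify this value, up to sign and an element of $K$,
with a $p$-adic Abel--Jacobi invariant of a cycle supported on $Y_b$, and conclude.

\section{Notations}\label{not}
\begin{itemize}
\item In case (I), $k=3$ and $P=\PP^8$. In case (II), $k=2$ and $P=\PP(1^6,2)$. In both
cases $X=\{f=0\}\subset P$, and $B$ parametrises the hyperplanes $P_b\subset P$ (defined
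by forms of degree one) for which $Y_b=X\cap P_b$ is smooth.
\item In case (III), $k=3$ and $V=\{q=c=0\}$, with $\deg q=2$ and $\deg c=3$. The variety
$B\subset\mathbb A^8$ parametrises the linear forms $b$ for which the cubic
$Y_b=\{c+bq=0\}\subset\PP^7$ is smooth. It is non-empty by Bertini's theorem and the
smoothness of $V$. We identify $Y_b$ with its strict transform in $X$.
\item $\cY\subset X\times B$ is the total space, $m=\dim B$, and $r$ is the rank of
$\cH$. Thus $m=8,5,8$ in the three cases.
\item The variation $\cH$ has Hodge types $(1,-1),(0,0),(-1,1)$. The Hodge numbers are
$8,70,8$ for a cubic sixfold and $5,51,5$ for a quartic double fourfold. In particular
$\cH/F^0\cH$ has rank $m$. The Hodge structure $\cX$ has types $(1,-2),\dots,(-2,1)$,
and $\cX/F^{-1}\cX$ is a line, of which we fix a basis.
\item The same letter denotes a variation and the associated algebraic vector bundle,
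with its Gauss--Manin connection $\nabla$ and Hodge filtration.
\item A point of $B$ is \emph{Hodge generic} if the Mumford--Tate group of $\cU_b$ is the
generic one. The other points form, locally, a countable union of proper closed analytic
subsets. The \emph{connected monodromy group} of a local system is the identity component
of the Zariski closure of its monodromy group.
\end{itemize}

\section{The family of divisors}\label{geometry}

\subsection{Monodromy.}
In each case $H^{2k-1}(Y_b)=0$, and the image of $H^{2k}(X)$ in $H^{2k}(Y_b)$ is spanned
by the $k$-th power of the hyperplane class. So the Gysin sequence of $Y_b\subset X$
gives \eqref{seq}.

\begin{lem}\label{SO}
The connected monodromy group of $\cH$ is $\SO(\cH_b)$.
\end{lem}

\begin{proof}
The complement of $B$ in $\PP^m$ or $\mathbb A^8$ is irreducible. In case (I) it is the
dual variety of $X$, and in case (II) that of the branch quartic. In case (III) it is an
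affine part of the dual variety of the cubic $\{c+x_8q=0\}\subset\PP^8$: this cubic has a
single singular point, and the $Y_b$ are its hyperplane sections missing that point. By
biduality, if the complement is a hypersurface then its general point corresponds to a
divisor with one ordinary double point. Hence the monodromy group is generated by the
reflections in a single orbit of vanishing cycles.

The total space $\cY$ is open in a projective bundle over $X$. By the global invariant
cycle theorem, the invariant classes in $H^{2k}(Y_b)$ come from $X$. So $\cH$ has no
invariants, and the vanishing cycles span $\cH_b$. It follows that $\cH_b$ is absolutely
irreducible, and that the monodromy group is either finite or Zariski dense in the
orthogonal group \cite[\S4.4]{De2}. A finite group would preserve a definite form, which
by irreducibility would be proportional to the intersection form. But the intersection
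form is indefinite, by the Hodge--Riemann relations.
\end{proof}

\subsection{The derivative of $\omega$.}
The section $\omega$ of $\cU^\vee$ is constant on $\cX$ and vanishes on $F^{-1}\cU$. By
Griffiths transversality $\nabla\omega$ vanishes on $\cX+F^0\cU$, so it factors through
$\kappa$.

\begin{lem}\label{deriv}
The map $\nabla\omega:T_B\to(\cH/F^0\cH)^\vee$ is an isomorphism.
\end{lem}

\begin{proof}
Up to a Tate twist, $\cU_b^\vee=H^{2k+1}(X,Y_b)$, and $\omega_b$ is the unique element of
$F^{k+2}H^{2k+1}(X,Y_b)$ lifting a fixed generator of $F^{k+2}H^{2k+1}(X)$. The target of
$\nabla\omega$ is $H^{k+1,k-1}(Y_b)$. Let $\Omega_Q$ denote the standard twisted form of
top degree on a weighted projective space $Q$. We use two classical facts. First, the
pole order filtration along a normal crossing divisor computes the Hodge filtration
\cite[II.3]{De1}. Second, if $Y_b=\{g=0\}\subset Q$, then
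\begin{equation}\label{res}
\nu\longmapsto\Res\bigl(\nu\,\Omega_Q/g^k\bigr)
\end{equation}
is an isomorphism from the forms of degree one on $Q$ onto $H^{k+1,k-1}(Y_b)$
(\cite{Gr}, \cite{St}).

In cases (I) and (II) the form $\Omega_P/f^k$ has top degree, so it defines a class in
$H^{2k+2}(P\setminus X,P_b\setminus Y_b)$. Its residue lies in $F^{k+2}H^{2k+1}(X,Y_b)$,
by the first fact applied to $P$ and $P_b$. It lifts the generator
$\Res(\Omega_P/f^k)$ of $F^{k+2}H^{2k+1}(X)$, so it is $\omega_b$ up to a constant.
Choose coordinates with $P_b=\{x_0=0\}$ and move this hyperplane to
$\{x_0=\epsilon\nu\}$. The integral of $\Omega_P/f^k$ over a relative cycle has
derivative $\pm\int\nu\,\Omega_{P_b}/f^k$ at $\epsilon=0$, the integral being taken over
the boundary of the cycle. Hence $\nabla\omega$ is a non-zero multiple of \eqref{res}.

In case (III) the exceptional divisor $E\subset X$ is a $\PP^1$-bundle over $V$, which
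$Y_b$ meets transversally in a section. So $H^i(E,E\cap Y_b)=H^{i-2}(V)(-1)$. By the
Gysin sequence, the restriction
\[
H^7(X,Y_b)\lo H^7(\PP^7\setminus V,Y_b\setminus V)
\]
is injective, with cokernel of type $(4,4)$. The groups $H^6$ and $H^7$ of
$\PP^7\setminus V$ vanish, so the target is $H^6(Y_b\setminus V)$. Thus $\omega_b$ spans
$F^5H^6(Y_b\setminus V)$. This line contains
\[
\eta_b=\Res_{Y_b}\frac{\Omega_{\PP^7}}{q\,(c+bq)^2},\qquad\text{and}\qquad
\nabla_\nu\eta=-2\Res_{Y_b}\frac{\nu\,\Omega_{\PP^7}}{(c+bq)^3}.
\]
Write $\eta=u\omega$ for a function $u$. Both $\nabla\eta$ and $\nabla\omega$ take values
in $H^6_\prim(Y_b)\subset H^6(Y_b\setminus V)$, and $\omega$ does not lie in this
subspace. So $u$ is constant, and again $\nabla\omega$ is a non-zero multiple of
\eqref{res}.
\end{proof}

Lemmas~\ref{SO} and~\ref{deriv} remain true if $B$ is replaced by a non-empty irreducible
variety \'etale over it. \emph{From now on we make such replacements freely.} In
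particular we assume that $B$ is affine, that it has global \'etale coordinates, and that
the monodromy group of $\cU$ has connected Zariski closure.

\subsection{Reduction to divisor classes.}
\begin{lem}\label{coniveau}
After replacing $B$, there are a smooth projective family $\cT\to B$ of relative
dimension $k+1$, a $B$-morphism $j:\cT\to\cY$ and a relative correspondence $\Gamma$ with
rational coefficients, inducing $\Gamma^*:H^{2k}(Y_b)(k)\to H^2(T_b)(1)$, such that
$j_*\Gamma^*$ is the identity.
\end{lem}

\begin{proof}
We have $\CH_i(Y_b)_\QQ=\QQ$ for $i\le k-2$. For $i=0$ this holds because $Y_b$ is Fano,
and for $1$-cycles on a cubic sixfold it is proved in \cite{ELV}. Apply the generalised
decomposition of the diagonal \cite[Theorem 10.29]{Vo3} to the geometric generic fibre
$Y$. It writes the diagonal as a sum of product cycles acting as zero on $H^{2k}(Y)$ and
of a cycle supported on $T'\times Y$, with $T'$ of pure codimension $k-1$. Lift the last
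cycle to $T\times Y$, where $T$ is a desingularisation of $T'$, and spread out.
\end{proof}

\section{Functional transcendence: proof of Theorem~\ref{AL}.}\label{trans}

\subsection{The monodromy of $\cU$.}
Let $b$ be Hodge generic, put $H=\cH_b$, and let $G$ be the connected monodromy group of
$\cU$ at $b$. By Andr\'e's theorem \cite[Theorem 1]{An}, $G$ is normal in the
Mumford--Tate group of $\cU_b$. It acts trivially on $\cX$ and maps onto $\SO(H)$. The
kernel is an $\SO(H)$-stable subspace of $\Hom(H,\cX)$. So we have an exact sequence
\[
0\lo\Hom(H,A)\lo G\lo\SO(H)\lo1
\]
for a subspace $A\subset\cX$. By normality, $A$ is a sub-Hodge structure.

\begin{lem}\label{A}
The linear form $\omega$ does not vanish on $A_\CC$.
\end{lem}

\begin{proof}
Suppose it does. The group $G$ acts on $\cU_b/A$ through $\SO(H)$, so the invariants of
$(\cU/A)^\vee$ map bijectively onto $(\cX/A)^\vee$. By the theorem of the fixed part
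\cite{SZ} they form a constant subvariation. By strictness,
$\omega|_\cX\in F^2(\cX/A)^\vee$ then lifts to a flat section of $F^2\cU^\vee$. The only
lift to $F^2\cU^\vee$ is $\omega$. So $\omega$ is flat, contrary to Lemma~\ref{deriv}.
\end{proof}

\begin{lem}\label{sub}
Let $C\subset B$ be an irreducible subvariety of positive dimension containing a Hodge
generic point. Then the connected monodromy group $G_C$ of $\cU$ on the smooth locus of
$C$ equals $G$.
\end{lem}

\begin{proof}
By Baire's theorem we may take the Hodge generic base point in the smooth locus of $C$.
Andr\'e's theorem, applied on that locus, shows that $G_C$ is normal in $G$. Its image in
$\SO(H)$ is therefore either everything or trivial. In the first case $G_C$ contains its
commutators with $\Hom(H,A)$. These span $\Hom(H,A)$, so $G_C=G$.

In the second case $G_C=\Hom(H,A')$ for a sub-Hodge structure $A'\subset A$. On a finite
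\'etale cover $C'$ of the smooth locus of $C$, the variation $\cH$ is constant and $\cU$
is unipotent. Its monodromy $H_1(C',\QQ)\to\Hom(H,\cX)$ is a morphism of mixed Hodge
structures \cite{HZ} with image $\Hom(H,A')$. So this image has only the types $(-1,0)$
and $(0,-1)$. As $H$ contains the types $(1,-1)$ and $(-1,1)$, we get $A'=0$. Then $\cU$
is a constant variation on $C'$. Hence $\omega$ is flat along $C$, contrary to
Lemma~\ref{deriv}.
\end{proof}

\subsection{The Ax--Schanuel theorem.}
Parallel transport from $b$ gives a flat local section of the algebraic bundle of linear
isomorphisms $\cU_b\to\cU_s$, $s\in B$. Since $\nabla$ has regular singularities, the
Zariski closure $\mathcal P$ of this section is a $G_\CC$-torsor over $B$. We use the
following case of the Ax--Schanuel theorem for period torsors.

\begin{theor}[\cite{BT}, {\cite[Theorem A]{BCFN}}]\label{AS}
Let $\gamma$ be a non-constant holomorphic arc in $B$ centred at $b$. Suppose that the
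Zariski closure of its flat lift to $\mathcal P$ has dimension at most $\dim G$. Then
$\gamma$ lies in an irreducible subvariety of $B$ on which the connected monodromy group
of $\cU$ is strictly smaller than $G$.
\end{theor}

The sparseness hypothesis of \cite{BCFN} holds here because the Lie algebra of $G$ is
perfect.

\subsection{Proof of Theorem~\ref{AL}.}
Put $\ell(\tau)=\ell_0+\tau\ell_1+\tau^2\ell_2\in\cU_b$. Let $\Sigma$ be the variety of
pairs $(g,\tau)\in\mathcal P\times\CC$ such that
\[
\ell(\tau)\notin\cX,\qquad\kappa(g\ell(\tau))=0,\qquad\omega(g\ell(\tau))=0 .
\]
We bound the fibres of $\Sigma\to B\times\CC$. Fix $(s,\tau)$ with $\ell(\tau)\notin\cX$.
The map $g\mapsto g\ell(\tau)$ sends $\mathcal P_s$ onto an orbit $O\subset\cU_s$ of the
connected monodromy group at $s$. By Witt's theorem, $O$ maps onto a punctured affine
quadric $\{v\ne0:\langle v,v\rangle=\text{const}\}$ of $\cH_s$. Both maps have
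equidimensional fibres.

The intersection form is not identically zero on $F^0\cH_s$, so the condition $\kappa=0$
has codimension $m$ in the quadric. The fibres of $O$ over the quadric are unions of
cosets of $A_\CC$, so by Lemma~\ref{A} the condition $\omega=0$ has codimension one in
each of them. Therefore
\[
\dim\Sigma\le(m+1)+(\dim G-m-1)=\dim G .
\]
The flat lift of $\gamma$ lies in the projection of $\Sigma$ to $\mathcal P$. If $\gamma$
were not constant, Theorem~\ref{AS} would contradict Lemma~\ref{sub}.\qed

\section{A Hodge class in general position}\label{general}

For $\ell\in\cU_b$ let $\tilde\ell$ be the flat section with value $\ell$ at $b$. If
$\ell\in F^0\cU_b$ then $\kappa(\tilde\ell)$ vanishes at $b$. We denote its differential
there by
\[
J_\ell:T_bB\lo\cH_b/F^0\cH_b .
\]
Up to sign this is the Kodaira--Spencer map applied to $\ell$. It is algebraic in
$(b,\ell)$, and depends only on the image of $\ell$ in $F^0\cH_b/F^1\cH_b$. We call
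$(b,\ell)$ \emph{non-degenerate} if $J_\ell$ is invertible.

\begin{lem}\label{nondeg}
The non-degenerate pairs form a dense Zariski open subset of the total space of $F^0\cU$.
\end{lem}

\begin{proof}
It suffices to find one such pair. Let $b$ be Hodge generic, and let $\ell\in F^0\cU_b$
have non-zero image $\lambda\in\cH_b$. Let $\gamma$ be an arc through $b$ along which
$\kappa(\tilde\ell)=0$. As $\nabla\omega$ factors through $\kappa$, the function
$\omega(\tilde\ell)$ is constant along $\gamma$, hence zero. By Theorem~\ref{AL} with
$\ell_1=\ell_2=0$, the arc is constant.

Over a small ball around $b$, parallel transport maps the total space of $F^0\cH$ to
$\cH_b$. Both manifolds have dimension $r$, and we have just seen that $(b,\lambda)$ is
isolated in its fibre. So the map is a local isomorphism at some nearby point. At such a
point $J$ is invertible.
\end{proof}

Let $N\ge2$ and let $\mathfrak m$ be the maximal ideal of $b$. Modulo $\mathfrak m^N$,
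the section $\tilde\ell$ is the unique one with value $\ell$ satisfying
$\nabla\tilde\ell\equiv0$ modulo $\mathfrak m^{N-1}$. This characterisation, and hence
the next definition, makes sense over any algebraically closed field $\mathbf k$ in which
$N!$ is invertible, once a model of our data is chosen.

\begin{defi}\label{special}
A pair $(b,\ell_0)$ with $\ell_0\in F^0\cU_b$ is \emph{$N$-special} if there are vectors
$\ell_1,\ell_2\in\cU_b$ with $\kappa(\ell_1)\neq0$, and a point
$\gamma\in B(\mathbf k[\tau]/\tau^N)$ reducing to $b$, such that $\kappa$ and $\omega$
both vanish on
$\tilde\ell_0(\gamma)+\tau\tilde\ell_1(\gamma)+\tau^2\tilde\ell_2(\gamma)$.
\end{defi}

\begin{prop}\label{start}
There exist $N\geq2$, a point $b_0\in B(\CC)$, a Hodge class $\lambda\in\cH_{b_0}$ and a
lift $\ell_0\in F^0\cU_{b_0}$ of $\lambda$ such that:
\begin{enumerate}
\item $(b_0,\ell_0)$ is non-degenerate and is not $N$-special;
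\item $\Gamma^*\lambda=c_1(L)$ for a line bundle $L$ on $T_{b_0}$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\mathcal D$ be the variety of quadruples $(b,\ell_0,\ell_1,\ell_2)$ with
$(b,\ell_0)$ non-degenerate and $\ell_1,\ell_2\in\cU_b$. At each point of $\mathcal D$
the implicit function theorem gives a unique holomorphic arc $\gamma(\tau)$ through $b$
on which $\kappa(\tilde\ell_0+\tau\tilde\ell_1+\tau^2\tilde\ell_2)$ vanishes. Its
truncation is the unique solution modulo any power of $\tau$. Along this arc write
\[
\omega(\tilde\ell_0+\tau\tilde\ell_1+\tau^2\tilde\ell_2)=\sum_{i\ge1}c_i\tau^i .
\]
The $c_i$ are regular functions on $\mathcal D$. By noetherianity there is $N\geq 2$ such
that they all vanish wherever those with $i<N$ do.

Suppose that $(b,\ell_0)$ is non-degenerate and $N$-special. Then all the $c_i$ vanish
for suitable $\ell_1,\ell_2$ with $\kappa(\ell_1)\ne0$, and the last condition forces
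$\gamma$ to be non-constant. By Theorem~\ref{AL}, $b$ is not Hodge generic. The set of
such $b$ is constructible and contains no Hodge generic point, so it is not Zariski
dense. After shrinking $B$, no non-degenerate pair is $N$-special.

We finish with Green's density argument (cf.\ \cite[\S5.3.4]{Vo3}). By
Lemma~\ref{nondeg} there is $b$ for which $\det J$ is a non-zero polynomial on
$F^0\cH_b/F^1\cH_b$. It is then non-zero at some real class $\lambda'$ of type $(0,0)$.
By the implicit function theorem, every rational class $\lambda$ close enough to
$\lambda'$ lies in $F^0\cH$ at a point $b_0$ close to $b$, and $J$ is still invertible
there. This gives (1) for any lift $\ell_0\in F^0\cU_{b_0}$ of any non-zero multiple of
$\lambda$. By the Lefschetz theorem on $(1,1)$-classes, a suitable multiple
satisfies~(2).
\end{proof}

We fix these data and write $J=J_{\ell_0}$. Note that $\lambda=j_*c_1(L)$ is algebraic.

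\section{Ramified liftings}\label{lift}

\subsection{Choice of a prime.}
Choose a subring $\Lambda\subset\CC$, finitely generated and smooth over $\ZZ$, whose
fraction field contains $F$ and a field of definition of $\Gamma$, with the following
properties.
\begin{itemize}
\item[(a)] $B$ has a smooth model over $\Lambda$. The objects $X$, $\cY$, $\cT$, $j$,
$b_0$, $L$ and \'etale coordinates $t_1,\dots,t_m$ vanishing at $b_0$ extend over
$\Lambda$, and the families remain smooth and projective.
\item[(b)] The Hodge and logarithmic Hodge cohomology sheaves of these families are
locally free, and the Hodge spectral sequences degenerate. The de Rham realisation of
\eqref{seq} is exact and strict for the filtrations. The vector $\ell_0$ and our basis
of $\cX/F^{-1}\cX$ are defined over $\Lambda$, and $J$ is invertible over $\Lambda$.
\item[(c)] $(N+2k+3)!$ is invertible in $\Lambda$, and $(b_0,\ell_0)$ is not $N$-special
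in any geometric fibre over $\Spec\Lambda$.
\end{itemize}
To achieve (c), observe that the triples $(\ell_1,\ell_2,\gamma)$ of
Definition~\ref{special} form a $\Lambda$-scheme of finite type. Its generic fibre is
empty by Proposition~\ref{start}, so it becomes empty after localising $\Lambda$.

The next lemma adapts an argument used by Ogus and by Bogomolov and Zarhin \cite{BZ} to
find primes of ordinary reduction.

\begin{lem}\label{prime}
For infinitely many $p$ there is a homomorphism $\Lambda\to\FF_p$ for which the trace $a$
of Frobenius on $H^{2k}_\prim(k)$ of the reduction of $Y_{b_0}$ is not $p$-integral.
\end{lem}

\begin{proof}
We may invert any finite set of primes in $\Lambda$, so it is enough to find one such
homomorphism. Fix a prime $l>2r$ and invert it. By the Weil conjectures $a\in\ZZ[1/p]$
and $|a|\le r$. Suppose that $a\in\ZZ$ for every homomorphism to a prime field.

Let $\rho:\pi_1(\Spec\Lambda)\to\mathrm{GL}_r(\ZZ_l)$ be the representation on
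$H^{2k}_\prim(Y_{b_0},\ZZ_l(k))$, and let $\Pi$ be the kernel of $\rho$ modulo $l$. If
the Frobenius element lies in $\Pi$ then $a\equiv r$ modulo $l$, so $a=r$. The Frobenius
elements of points with prime residue field are dense, by Chebotarev's theorem
\cite{Se}. So $\rho$ has trace $r$ on all of $\Pi$, and $\rho(\Pi)$ is unipotent. Now
specialise to a point of $\Spec\Lambda$ with values in a number field. The resulting
Galois representation is unipotent on an open subgroup, so its Hodge--Tate weights at $l$
are all zero. This contradicts the Hodge--Tate decomposition, since $h^{1,-1}=m\neq0$.
\end{proof}

Fix such a homomorphism. As $\Lambda$ is smooth, it lifts to $\Lambda\to\ZZ_p$. We make
the lift injective by sending a system of \'etale coordinates on $\Spec\Lambda$ to
algebraically independent $p$-adic integers. This embeds $F$ in $\QQ_p$, and from now on
we work over $\ZZ_p$.

\subsection{Frobenius.}
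Let $M$ be the module of sections of $\cU$ over the completion
$\ZZ_p[[t]]=\ZZ_p[[t_1,\dots,t_m]]$ of $B$ along $b_0$, and let $M(0)$ be its fibre at
$t=0$. Let $\varphi$ be the Frobenius of \S\ref{frob} divided by $p^{k+1}$, and put
$\nabla_i=\nabla_{\partial/\partial t_i}$. Then $F^{-2}M=M$ and
\begin{equation}\label{phi}
\varphi(F^nM)\subset p^nM,\qquad\nabla_i\varphi=p\,t_i^{p-1}\varphi\nabla_i .
\end{equation}
Choose a basis of $M$ adapted to the filtration, consisting of a constant basis of $\cX$
and of lifts of a basis of $\cH$. It identifies $M$ with $M(0)\otimes\ZZ_p[[t]]$ in such
a way that the filtration, $\kappa$ and $\omega$ are constant.

The endomorphism $p\varphi$ of $\cH_{b_0}$ is integral, and modulo $p$ it kills $F^0$. It
induces an endomorphism $\hw$ of $(\cH_{b_0}/F^0)\otimes\FF_p$, the Hasse--Witt operator.
By \cite{KM} the trace of $\hw$ is $pa$ modulo $p$, which is non-zero by our choice of
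$p$. Hence \emph{$\hw$ is not nilpotent}.

Let $s$ be the flat section with $s(0)=\ell_0$. In multi-index notation,
\[
s=\sum_I\frac{t^I}{I!}\,s_I,\qquad s_I\in F^{-|I|}M(0),
\]
because the matrices of $\nabla$ are integral and lower the filtration by at most one.
We write $s_i$ for the coefficient of $t_i$. Thus $\kappa(s_i)$ is the $i$-th column of
$J$.

As $\lambda$ is algebraic, it is fixed by $\varphi$. So at $t=0$ we have
$\varphi(\ell_0)=\ell_0+x$ with $x\in\cX$, and $x$ is integral by \eqref{phi}. The flat
sections $\varphi(s)$ and $s+x$ agree at the origin, hence everywhere. Regard $s_I$ as an
element of $M$ and put $u_I=p^{\min(|I|,2)}\varphi(s_I)$. By \eqref{phi} and Griffiths
transversality,
\begin{equation}\label{uI}
u_I\in M,\qquad\nabla_iu_I\in t_i^{p-1}M ,
\end{equation}
and the identity $s=\varphi(s)-x$ reads
\begin{equation}\label{dwork}
s=-x+\sum_I\frac{t^{pI}}{p^{\min(|I|,2)}\,I!}\,u_I .
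\end{equation}

\subsection{A second zero of $\kappa(s)$.}
Let $\pi$ satisfy $\pi^{p-1}=p$.

\begin{prop}\label{key}
There are a finite unramified extension $K$ of $\QQ_p$ and a point
$b\in(\pi\mathcal O_{K'})^m$, where $K'=K(\pi)$, such that
\[
\kappa(s(b))=0\qquad\text{and}\qquad\omega(s(b))\notin K .
\]
\end{prop}

\begin{proof}
Substitute $t=\pi y$ in \eqref{dwork}, so that $t_i^p=p\pi y_i^p$. For $|I|=n\ge3$ the
coefficient of $y^{pI}u_I(\pi y)$ is $p^{n-2}\pi^n/I!$. It is divisible by $p^{n-2}$,
because $v_p(I!)\le n/(p-1)$. So the coordinates of $s(\pi y)$ are power series in $y$
over $\ZZ_p[\pi]$ whose coefficients tend to zero, and modulo $p$
\begin{equation}\label{cong}
s(\pi y)\equiv(u_0-x)(\pi y)+\pi\sum_iy_i^p\,u_i(\pi y)
+\pi^2\sum_{|I|=2}\frac{y^{pI}}{I!}\,u_I(\pi y).
\end{equation}

We first solve $\kappa(s)=0$. The section $u_0-x$ has value $\ell_0$ at the origin. By
\eqref{uI} it agrees with $s$ to first order, so $\kappa(u_0-x)=Jt+O(t^2)$. Moreover
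$\kappa(u_i(0))\equiv\hw(\kappa(s_i))$ modulo $p$. Hence $\pi^{-1}\kappa(s(\pi y))$ has
integral coefficients, and its reduction modulo $\pi$ is
\begin{equation}\label{ASeq}
Jy+\hw\bigl((Jy)^{(p)}\bigr).
\end{equation}
Here $v^{(p)}$ is obtained from $v$ by raising each coordinate to the power $p$. The
$p$-linear endomorphism $v\mapsto-\hw(v^{(p)})$ of $\ol\FF_p^{\,m}$ is not nilpotent. It
is therefore bijective on a non-zero subspace, where it has a non-zero fixed vector by
Lang's theorem. So \eqref{ASeq} has a zero $\bar y\ne0$ over a finite field $\mathbf k$.
Let $K$ be the unramified extension of $\QQ_p$ with residue field $\mathbf k$. The
Jacobian matrix of \eqref{ASeq} is $J$, which is invertible. By Hensel's lemma $\bar y$
lifts to $y\in\mathcal O_{K'}^m$ with $\kappa(s(\pi y))=0$. Put $b=\pi y$.

Suppose that $\omega(s(b))\in K$. Since $\omega(\ell_0)=0$, congruence \eqref{cong} shows
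that $\omega(s(b))$ is divisible by $\pi$. As $K$ is unramified, it is then divisible by
$p$.

We have $N\le p-1$, so $\mathcal O_{K'}/\pi^N=\mathbf k[\tau]/\tau^N$, where $\tau$ is
the class of $\pi$. Let $\gamma$ be the reduction of $b$ to this ring. In it
$y_i^p=\bar y_i^{\,p}$. Define two vectors of $M(0)\otimes\mathbf k$ by
\[
\ell_1=\sum_i\bar y_i^{\,p}\,u_i(0),\qquad
\ell_2=\sum_{|I|=2}\frac{\bar y^{\,pI}}{I!}\,u_I(0).
\]
By \eqref{uI}, the sections $u_0-x$ and $u_I$ agree modulo $(p)+(t)^N$ with the flat
extensions of their values at the origin. So \eqref{cong} says that the reduction of
$s(b)$ is
\[
\tilde\ell_0(\gamma)+\tau\tilde\ell_1(\gamma)+\tau^2\tilde\ell_2(\gamma).
\]
Both $\kappa$ and $\omega$ vanish on this vector. Finally
$\kappa(\ell_1)=\hw((J\bar y)^{(p)})=-J\bar y\neq0$. Thus $(b_0,\ell_0)$ is $N$-special
over $\ol\FF_p$, contrary to (c).
\end{proof}

\section{End of the proofs of Theorems~\ref{main} and~\ref{arith}.}\label{final}

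\subsection{The $p$-adic Abel--Jacobi invariant.}
Let $W=H^{2k+1}(X_{\ol\QQ_p},\QQ_p(k+1))$, and let $E$ be a finite extension of $\QQ_p$.
A homologically trivial cycle $z$ of codimension $k+1$ on $X_E$ has an Abel--Jacobi class
$\AJ(z)\in H^1(E,W)$. The representation $W$ is crystalline, with Frobenius eigenvalues
of weight $-1$. So the logarithm of \S\ref{BKlog} gives a map
\[
\alpha=\omega\circ\log:H^1_f(E,W)\lo E .
\]
It is compatible with enlarging $E$. It is also compatible with Galois conjugation,
because $X$ and $\omega$ are defined over $\QQ_p$.

\begin{lem}\label{alg}
If $\AJ(z)\in H^1_f(E,W)$ and $z$ is zero in $\Griff(X_{\ol\QQ_p})$, then
$\alpha(\AJ(z))=0$.
\end{lem}

\begin{proof}
After enlarging $E$, a non-zero multiple of $z$ is the image under a correspondence of a
divisor of degree zero on a smooth projective curve $C$ over $E$. Let $W'\subset W$ be
the image of $H^1(C_{\ol\QQ_p},\QQ_p(1))$. Then $\AJ(z)$ maps to zero in $H^1(E,W/W')$.
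By functoriality of the logarithm, $\log\AJ(z)$ is represented by an element of
$D_\dR(W')$. This space is contained in $F^{-1}$, on which $\omega$ vanishes.
\end{proof}

\subsection{Proof of Theorem~\ref{arith}.}
By the blow-up formula it is enough to work on $X$. Let $p$, $K$, $K'$ and $b$ be as in
section~\ref{lift}. Let $\lambda(b)\in H^{2k}_\dR(Y_b)(k)$ be the image of $s(b)$. It
lies in $F^0$, because $\kappa(s(b))=0$.

The map $\Gamma^*$ is flat and preserves the Hodge filtrations. So $\Gamma^*\lambda(b)$
is the parallel transport of $c_1(L)$, and it lies in $F^1H^2_\dR(T_b)$. By the theorem
of Berthelot and Ogus (\S\ref{BOlift}) it equals $p^{-e}c_1(L')$ for some $e\ge0$ and
some line bundle $L'$ on $T_b$. Put
\[
z=p^{-e}j_*c_1(L')\in\CH^k(Y_b)_\QQ .
\]
By Lemma~\ref{coniveau} its class is $\lambda(b)$. This class is primitive, so $z$ is
homologically trivial as a cycle on $X_{K'}$.

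By \cite[\S9]{Ja}, $\AJ(z)$ is, up to sign, the pull-back of the \'etale realisation of
\eqref{seq} at $b$ along the class of $z$. By \S\ref{comp} this extension is crystalline,
so $\AJ(z)\in H^1_f(K',W)$. The operator $1-\varphi$ is invertible on
$\cX\otimes\QQ_p$, so there is $x'\in\cX\otimes\QQ_p$ with $(1-\varphi)x'=x$. Since
$\varphi(s)=s+x$, the flat section $s+x'$ is fixed by $\varphi$. Hence $s(b)+x'$ is the
Frobenius-invariant lift of $\lambda(b)$. As $\omega$ vanishes on $F^0\cU_b$, the formula
of \S\ref{BKlog} gives
\[
\alpha(\AJ(z))=\pm\bigl(\omega(s(b))+\omega(x')\bigr).
\]
Here $\omega(x')\in\QQ_p$, so by Proposition~\ref{key} this number is not in $K$. Choose
$\sigma\in\Gal(K'/K)$ which moves it. Then $\alpha(\AJ(\sigma z-z))\neq0$. By
Lemma~\ref{alg}, $\sigma z-z$ is non-zero in $\Griff(X_{\ol\QQ_p})$. Lemma~\ref{prime}
provides infinitely many choices of $p$.\qed

\subsection{Proof of Theorem~\ref{main}.}
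Suppose that $\Griff(V)$ is spanned by finitely many cycles. Let $F$ be a finitely
generated field over which $V$ and these cycles are defined. For every embedding
$F\hookrightarrow\QQ_p$ they span $\Griff(V_{\ol\QQ_p})=\Griff(V_{\ol F})$, so
$\Gal(\ol\QQ_p/\QQ_p)$ acts trivially on this space. This contradicts
Theorem~\ref{arith}.\qed

\appendix
\section{Results used from $p$-adic Hodge theory}

Consider a smooth projective family $Z$ of relative dimension $d<p-2$ over a smooth
$\ZZ_p$-scheme, with a relative smooth divisor $D$, possibly empty. Assume that its
logarithmic Hodge cohomology is locally free and that the Hodge spectral sequence
degenerates. Complete the base along a $\ZZ_p$-point, obtaining the ring $\ZZ_p[[t]]$.
Let $M$ be the $n$-th relative de Rham cohomology of $Z$, with logarithmic poles along
$D$, over this ring.

\subsection{Frobenius.}\label{frob}
The crystalline Frobenius is an endomorphism $\Phi$ of $M$, semilinear for
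$t_i\mapsto t_i^p$. It satisfies $\Phi(F^aM)\subset p^aM$ for $a\geq0$, and
$\nabla_i\Phi=p\,t_i^{p-1}\Phi\nabla_i$. The formal flat sections converge on the open
unit polydisc. See \cite{Ka} and, for the logarithmic case, \cite[IV, VI]{Fa}.

\subsection{Comparison.}\label{comp}
Let $b$ be a point of the open unit polydisc over a finite extension $E$ of $\QQ_p$, and
let $E_0\subset E$ be the maximal unramified subfield. Then
$H^n((Z_b\setminus D_b)_{\ol\QQ_p},\QQ_p)$ is crystalline, with Frobenius module
$M(0)\otimes E_0$. Its filtration is induced by the Hodge filtration of $M(b)[1/p]$,
through the isomorphism $M(0)\otimes E\simeq M(b)[1/p]$ given by evaluating flat
sections. These identifications respect Gysin sequences and cycle classes. See
\cite[V, VI]{Fa} and \cite[\S\S2--3]{BO}.

\subsection{Lifting line bundles.}\label{BOlift}
Take $D=\emptyset$, and let $\ol L$ be a line bundle on the special fibre of $Z_b$.
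Suppose that its crystalline Chern class lies in $F^1H^2_\dR(Z_b)$ under the
identification above. Then $\ol L^{\otimes p^e}$ lifts to $Z_b$ for some $e\geq 0$
\cite[Theorem 3.8]{BO}. The lift is algebraic by Grothendieck's existence theorem.

\subsection{The Bloch--Kato logarithm.}\label{BKlog}
Let $W$ be a crystalline representation of $\Gal(\ol\QQ_p/E)$ with
$D_{\mathrm{cris}}(W)^{\varphi=1}=0$. Let $H^1_f(E,W)$ be the group of crystalline
extensions of $\QQ_p$ by $W$. There is a functorial isomorphism
\[
\log:H^1_f(E,W)\lo D_\dR(W)/F^0 .
\]
Up to sign it sends an extension to $e_\varphi-e_F$, where $e_\varphi$ is the
Frobenius-invariant lift of $1$ and $e_F$ is any lift of $1$ lying in $F^0$
(\cite[\S3]{BK}, \cite[\S1]{Ne}).

\begin{thebibliography}{BCFN}
\bibitem[AC]{AC} A. Albano, A. Collino, \emph{On the Griffiths group of the cubic
sevenfold}, Math. Ann. 299 (1994).
\bibitem[An]{An} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the
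theorem of the fixed part}, Compositio Math. 82 (1992).
\bibitem[BT]{BT} B. Bakker, J. Tsimerman, \emph{Functional transcendence of periods and
the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.
\bibitem[BO]{BO} P. Berthelot, A. Ogus, \emph{$F$-isocrystals and de Rham cohomology I},
Invent. Math. 72 (1983).
\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag, J. Nagloo, \emph{A
differential approach to Ax--Schanuel, I}, arXiv:2102.03384.
\bibitem[BK]{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives},
The Grothendieck Festschrift I, Birkh\"auser, 1990.
\bibitem[BZ]{BZ} F. Bogomolov, Yu. Zarhin, \emph{Ordinary reduction of K3 surfaces},
Cent. Eur. J. Math. 7 (2009).
\bibitem[Cl]{Cl} H. Clemens, \emph{Homological equivalence, modulo algebraic equivalence,
is not finitely generated}, Publ. Math. IH\'ES 58 (1983).
\bibitem[De1]{De1} P. Deligne, \emph{\'Equations diff\'erentielles \`a points singuliers
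r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.
\bibitem[De2]{De2} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52
(1980).
\bibitem[ELV]{ELV} H. Esnault, M. Levine, E. Viehweg, \emph{Chow groups of projective
varieties of very small degree}, Duke Math. J. 87 (1997).
\bibitem[Fa]{Fa} G. Faltings, \emph{Crystalline cohomology and $p$-adic
Galois-representations}, Algebraic analysis, geometry, and number theory, Johns Hopkins
Univ. Press, 1989.
\bibitem[FIK]{FIK} D. Favero, A. Iliev, L. Katzarkov, \emph{On the Griffiths groups of
Fano manifolds of Calabi--Yau Hodge type}, Pure Appl. Math. Q. 10 (2014).
\bibitem[Gr]{Gr} P. Griffiths, \emph{On the periods of certain rational integrals I, II},
Ann. of Math. 90 (1969).
\bibitem[Gro]{Gro} B. Gross, \emph{On canonical and quasi-canonical liftings}, Invent.
Math. 84 (1986).
\bibitem[HZ]{HZ} R. Hain, S. Zucker, \emph{Unipotent variations of mixed Hodge
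structure}, Invent. Math. 88 (1987).
\bibitem[IM]{IM} A. Iliev, L. Manivel, \emph{Fano manifolds of Calabi--Yau Hodge type},
J. Pure Appl. Algebra 219 (2015).
\bibitem[Ja]{Ja} U. Jannsen, \emph{Mixed motives and algebraic $K$-theory}, Lecture Notes
in Math. 1400, Springer, 1990.
\bibitem[Ka]{Ka} N. Katz, \emph{Travaux de Dwork}, S\'eminaire Bourbaki, expos\'e 409
(1972).
\bibitem[KM]{KM} N. Katz, W. Messing, \emph{Some consequences of the Riemann hypothesis
for varieties over finite fields}, Invent. Math. 23 (1974).
\bibitem[Ne]{Ne} J. Nekov\'a\v r, \emph{On $p$-adic height pairings}, S\'eminaire de
Th\'eorie des Nombres, Paris 1990--91, Birkh\"auser, 1993.
\bibitem[No]{No} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc. Indian
Acad. Sci. Math. Sci. 99 (1989).
\bibitem[Sc]{Sc} C. Schoen, \emph{Complex multiplication cycles on elliptic modular
threefolds}, Duke Math. J. 53 (1986).
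\bibitem[Se]{Se} J.-P. Serre, \emph{Zeta and $L$ functions}, Arithmetical algebraic
geometry, Harper and Row, 1965.
\bibitem[St]{St} J. Steenbrink, \emph{Intersection form for quasi-homogeneous
singularities}, Compositio Math. 34 (1977).
\bibitem[SZ]{SZ} J. Steenbrink, S. Zucker, \emph{Variation of mixed Hodge structure I},
Invent. Math. 80 (1985).
\bibitem[Vo1]{Vo1} C. Voisin, \emph{Une approche infinit\'esimale du th\'eor\`eme de
H. Clemens sur les cycles d'une quintique g\'en\'erale de $\PP^4$}, J. Algebraic Geom. 1
(1992).
\bibitem[Vo2]{Vo2} C. Voisin, \emph{The Griffiths group of a general Calabi--Yau
threefold is not finitely generated}, Duke Math. J. 102 (2000).
\bibitem[Vo3]{Vo3} C. Voisin, \emph{Hodge theory and complex algebraic geometry II},
Cambridge Univ. Press, 2003.
\end{thebibliography}

\end{document}
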